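# R-equivalence is trivial on rationally connected varieties over $\mathbb C((t))$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two rational points of a smooth projective rationally connected variety over $\mathbb C((t))$ lie on a rational curve defined over $\mathbb C((t))$. There is no hypothesis on the dimension or the reduction. This answers a question of Colliot-Thélène for this field and strengthens the Hassett–Tschinkel weak approximation conjecture. On the way we give a short algebraic proof of weak approximation, valid in every characteristic.

## 1. Introduction

Let $X$ be a smooth projective, geometrically rationally connected variety over a field $K$. If $K$ is $\mathbb C((t))$ or the function field of a complex curve, then $X(K)\neq\emptyset$ [GHS03, CT11]. Two questions have guided the study of $X(K)$.

Hassett and Tschinkel [HT06] conjectured that weak approximation holds over function fields of complex curves. Colliot-Thélène asked whether $X(K)$ is a single *R-equivalence* class, that is, whether any two rational points are joined by a chain of $K$-morphisms $\mathbb P^1\to X$ ([CT11, §10], [Wit10, Question 1.20]). By work of Hassett and Roth–Starr [RS09], a positive answer over $\mathbb C((t))$ implies the Hassett–Tschinkel conjecture. Our main theorem gives this positive answer.

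**Theorem A.** *Let $K$ be a henselian discretely valued field whose residue field is algebraically closed of characteristic $0$, for example $K=\mathbb C((t))$. Let $X$ be a smooth projective, geometrically rationally connected variety over $K$. Then $X(K)$ is a single R-equivalence class. Every finite subset of $X(K)$ lies in $f(\mathbb P^1(K))$ for one very free $K$-morphism $f:\mathbb P^1\to X$.*

For convergent Laurent series, the theorem concerns a projective family of rationally connected varieties over a disc, with arbitrary central fibre. After shrinking the disc, any two holomorphic sections are joined by a meromorphic family of rational curves. No ramified base change is needed.

### Previous results

*R-equivalence.* Theorem A was known in these cases:

- varieties with good reduction [Kol04];
- rationally simply connected varieties, and smooth complete intersections in $\mathbb P^m$ with $\sum d_i^2\le m+1$ [Pir12];
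- quartic del Pezzo surfaces, and cubic surfaces with stable GIT limit [Tia15b];
- further special classes surveyed in [CT11, §10].

To my knowledge it was open even for cubic surfaces.

*Zero-cycles.* Applying Theorem A over all finite extensions of $K$ shows that $\deg:\mathrm{CH}_0(X)\to\mathbb Z$ is an isomorphism. Over Laurent fields, Tian [Tia20] proved this weaker statement for threefolds. He reduced the general case to the integral Hodge conjecture for one-cycles, which is the subject of the preprint [Wu26b].

*Weak approximation.* This was proved at places of good reduction in [HT06], for isotrivial families in [TZ19], and for cubic hypersurfaces in [Tia15a]. The full conjecture over $\mathbb C$ is obtained by complex analysis in the recent preprint [Wu26a], building on [DGX26]. The introduction of [Wu26a] also reports a preprint of Liu, and announced work of Starr and Tian on the separably rationally connected case.

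We need weak approximation as an input. To avoid relying on these preprints, we prove it here, without claiming priority for the statement.

**Theorem B.** *Let $B$ be a smooth projective connected curve over an algebraically closed field $k$ of any characteristic. Every smooth projective, separably rationally connected variety over $k(B)$ satisfies weak approximation at all places.*

### Method

Section 3 shows that approximately compatible local points on a curve over $k((\pi))$ can be patched, with a tolerance that does not depend on the curve or its model. This adapts the comb technique of [KMM92, GHS03] to the patching framework of [HHK09].

Section 4 deduces Theorem B. It combines a pencil of covers, as in [dJS03], with the local-to-global principle of [RS09].

Section 5 exchanges the roles of the two variables in $k[[\tau,t]]$ to show that R-equivalence is closed under specialization in algebraic families of sections.

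Section 6 lets the two branch points of a double cover collide at $t=0$. A dimension argument in the spirit of Mumford and Roitman then leaves only one class. Approximating at the two places of a double cover is suggested by [Tia15a].

Section 7 passes from algebraic to formal coefficients.

## 2. Conventions

An *SRC variety* is a smooth projective, geometrically separably rationally connected variety $X$. We fix an embedding $X\subset\mathbb P^m$ and assume $n=\dim X\ge1$.

A *valued field* has a non-archimedean absolute value. Vectors carry the maximum norm. On $\mathbb P^m$ we use the distance
$$d(x,x')=\frac{\max|x_ix'_j-x_jx'_i|}{\max|x_i|\,\max|x'_j|}.$$
On the unit polydisc of a standard chart it equals $|x-x'|$. We have $d(x,x')<1$ exactly when $x$ and $x'$ have the same reduction.

We use two standard facts.

**(K)** ([Kol99, Theorem 1.4], [Kol04, Theorem 23].) Let $X$ be an SRC variety over a large field $E$, for instance a nontrivially valued henselian field. Every finite set of mutually R-equivalent points, and in particular every single point, lies in $f(\mathbb P^1(E))$ for a very free $E$-morphism $f$. In the henselian case, deforming $f$ with one point fixed shows that R-equivalence classes are open.

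**(S)** Let $k$ be algebraically closed, $k'\supset k$ a field, and $X$ a projective variety over $k(B)$. Suppose $s\in X(k'(B))$ satisfies $d(s,x_b)\le|t_b|^N$ for finitely many $b\in B$, where $t_b$ is a local parameter and $x_b\in X(k((t_b)))$. Write coordinates of $s$ in $A\otimes_k k(B)$, with $A\subset k'$ a finitely generated $k$-algebra. Then the same inequalities hold for the specializations of $s$ on a dense open subset of $\operatorname{Spec}A$. Indeed, each inequality follows from the vanishing of certain Laurent coefficients and the non-vanishing of one other.

In Sections 3–6, $k$ is algebraically closed and uncountable. By (S), this suffices for Theorem B.

## 3. Patching with a uniform tolerance

A *surface* is a normal integral scheme $\mathcal C$, flat and projective of relative dimension one over $k[[\pi]]$. Let $F$ be its function field. The special fibre $\mathcal C_0$ may be reducible and non-reduced.

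For a generic point $\eta$ of $\mathcal C_0$, let $F_\eta$ be the completion of $F$ at $\eta$. For a closed point $P$, put $A_P=\widehat{\mathcal O}_{\mathcal C,P}$ and $F_P=\operatorname{Frac}A_P$. The ring $A_P$ is a normal domain.

A height one prime $\wp\subset A_P$ is a *branch* if it contains $\pi$, and is *horizontal* otherwise. Each branch lies on one $\eta$, and the completion $F_\wp$ of $F_P$ at $\wp$ contains $F_\eta$. We normalize the absolute values of $F_\eta$ and $F_\wp$ to extend that of $k((\pi))$.

**Proposition 3.1.** *Let $X$ be an SRC variety over a valued extension $F_0$ of $k((\pi))$. There is a number $0<r<1$ with the following property.*

*Let $\mathcal C$ be any surface with $F\supset F_0$, such that every $F_\eta$ is a valued extension of $F_0$. Suppose given $x_\eta\in X(F_\eta)$ for all $\eta$ and $\varphi_P\in X(F_P)$ for all $P$, with*
$$d(\varphi_P,x_\eta)\le r\quad\text{in }F_\wp$$
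*whenever $\wp$ is a branch at $P$ lying on $\eta$.*

*Then there is $x\in X(F)$ with $d(x,x_\eta)<1$ for all $\eta$. It can be chosen arbitrarily close to the $\varphi_P$ at finitely many prescribed horizontal primes.*

*Proof.* We use Hensel's lemma in the following form.

**(H)** Let $A$ be a $\pi$-adically complete ring and $h\in\pi A$ a non-zero-divisor. Let $G(\delta,\epsilon)$ be a vector of $m-n$ polynomials in $n+(m-n)$ variables. Suppose its coefficients lie in $h^{-1}A$, its constant term lies in $h^2A$, and none of the monomials $\epsilon_i$ occurs. Then for each $\delta\in h^3A^n$, the equation $\epsilon=G(\delta,\epsilon)$ has a unique solution in $h^2A^{m-n}$.

To see this, substitute $\delta=h^3\delta'$ and $\epsilon=h^2\epsilon'$, and divide by $h^2$. The new right side has coefficients in $A$, and its terms of degree at least two are divisible by $h$. It is therefore a contraction in $\epsilon'$.

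**Step 1: coordinates.** Fix forms of one degree defining the scheme $X$. The $(m-n)$-minors of their Jacobian matrix have no common zero on $X$. By the Nullstellensatz, the largest of these minors is bounded below by a positive constant. This bound holds at all points of $X$ over all valued extensions of $F_0$, normalized by $\max|x_i|=1$.

Make a general linear change of coordinates over $k$, which is an isometry. Let $H$ consist of $m-n$ general $k$-linear combinations of the forms, dehomogenized. Write $y$ for the first $n$ affine coordinates, and $H'$ for the Jacobian matrix of $H$ with respect to the others.

Since $k$ is infinite and there are finitely many $\eta$, every $x_\eta$ now lies in the unit polydisc, and $\det H'(x_\eta)$ is as large as the largest minor. Hence there is an integer $c\ge1$, depending only on $X$, with the following property. Whenever $|a-x_\eta|\le|\pi|^c$, the matrix $H'(a)$ is invertible and
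$$G_a(\delta,\epsilon)=\epsilon-H'(a)^{-1}H\big(a+(\delta,\epsilon)\big)$$
has coefficients of absolute value at most $|\pi|^{-c}$.

The monomials $\epsilon_i$ do not occur in $G_a$. The equation $\epsilon=G_a(\delta,\epsilon)$ means $H(a+(\delta,\epsilon))=0$. We deduce:

$(*)$ *A zero $x_\eta+(\delta,\epsilon)$ of $H$ over a complete extension of $F_\eta$, with $|\delta|\le|\pi|^{3c}$ and $|\epsilon|\le|\pi|^{2c}$, is determined by $\delta$ and lies on $X$.*

Uniqueness follows from (H). Applying (H) over a ring of restricted power series expresses $\epsilon$ as a convergent series in $\delta$. The equations of $X$ vanish identically on this series, because $X$ and $\{H=0\}$ agree near $x_\eta$.

**Step 2: rational curves of uniform size.** We claim that, after enlarging $c$ in a way that depends only on $X$, there is for each $\eta$ a family of morphisms $f_\beta:\mathbb P^1\to X$ such that
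$$f_\beta(0)=x_\eta,\qquad (y\circ f_\beta)'(0)=\beta,\qquad d(f_\beta(v),x_\eta)<1\ \text{ for }|v|\le|\pi|^c.$$
Here $\beta$ ranges over the closed $n$-dimensional polydisc $|\beta|\le|\pi|^c$. The coordinates of $f_\beta$, in an affine open subscheme of $\operatorname{Hom}_{F_0}(\mathbb P^1,X)$, are convergent power series in $\beta$ over $F_\eta$.

Let $\mathcal M$ be the scheme of very free curves. Since $H^1(f^*T_X(-2))=0$, the map $\mathcal M\to TX$, $f\mapsto(f(0),f'(0))$, is smooth. Pass to Berkovich spaces over the completion of $F_0$.

For $\xi\in X^{\rm an}$, the zero tangent vector at $\xi$ lifts to $\mathcal M(\mathcal H(\xi))$: take a curve from (K) and compose it with $v\mapsto v^2$. It follows that $\mathcal M\to TX$ has an analytic section near this vector. Indeed, write $\mathcal M$ locally as étale over $TX\times\mathbb A^j$, and approximate the last $j$ coordinates of the lift by rational functions on $TX$. Restricting to their graph gives an étale map with trivial extension of completed residue fields. Such a map is a local isomorphism [Ber93, Theorem 3.4.1].

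Shrink the domain of this section to the tangent vectors of length at most $\rho$ over a compact neighbourhood of $\xi$. For small $\rho$, its curves satisfy $d(f(v),f(0))<1$ on $|v|\le\rho$. Finitely many such neighbourhoods cover the compact space $X^{\rm an}$. By Step 1, the length of a tangent vector at $x_\eta$ is at most a fixed multiple of the length of its $y$-part. This proves the claim.

Write $f_\beta(v)-x_\eta=\sum_{j\ge1}c_j(\beta)v^j$. By the Cauchy estimates, $c_j$ is bounded by $|\pi|^{-cj}$ and has Lipschitz constant at most $|\pi|^{-c(j+1)}$. Fix $v$ with $|v|=|\pi|^{4c}$ and put $\delta=\beta v$. Then $|f_\beta(v)-x_\eta|\le|\pi|^{3c}$, and
$$y(f_\beta(v))=y(x_\eta)+\delta+e(\delta),\quad |e(\delta)|\le|\pi|^{6c},\quad |e(\delta)-e(\delta')|\le|\pi|^c|\delta-\delta'|.\tag{1}$$

We prove the proposition with $r=|\pi|^{5c}$.

**Step 3: moving the local points.** Let $O_P$ be the product of the valuation rings of the fields $F_\wp$, over the branches at $P$. By normality, $A_P[1/\pi]\cap O_P=A_P$. Every element of $F_P\cap O_P$ has a denominator in $A_P\cap O_P^\times$.

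Choose $a\in F^m$ so close to all the $x_\eta$ that $|a-x_\eta|\le r$ and $|G_a(0,0)|\le|\pi|^{2c}$. Choose a finite set $S$ of closed points that meets every component of $\mathcal C_0$, and contains the singular points of $(\mathcal C_0)_{\rm red}$ and the points carrying the prescribed horizontal primes. Enlarge $S$ so that $a$, $\pi^{-2c}G_a(0,0)$ and the coefficients of $\pi^cG_a$ are regular along $\mathcal C_0\setminus S$.

A further finite set $T\subset\mathcal C_0\setminus S$ will be chosen in Step 4. Put $U=\mathcal C_0\setminus(S\cup T)$, which is affine. Let $A_U$ be the ring of functions on $U$ in the formal completion of $\mathcal C$. We construct three kinds of local points.

(a) For $\delta_U\in\pi^{5c}A_U^n$, statement (H) with $h=\pi^c$ gives a zero of $H$ in $A_U^m$. Its $y$-part is $y(a)+\delta_U$.

(b) Let $P\in S$. The coefficients of $\pi^cG_{\varphi_P}$ lie in $F_P\cap O_P$. Choose a common denominator $g_P\in A_P\cap O_P^\times$. By prime avoidance, we may make $g_P$ vanish to any desired order at the prescribed horizontal primes.

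For $\delta_P\in\pi^{5c}g_P^3A_P^n$, statement (H) with $h=\pi^cg_P$ gives a zero of $H$ in $\varphi_P+h^2A_P^m$. Its $y$-part is $y(\varphi_P)+\delta_P$.

(c) Consider points $P\notin S$ on the component $\eta$. An element of $F_\eta$ is a limit of a sequence in $F$, so it lies in $A_P[1/\pi]$ for all but countably many $P$. We choose $T$ among the infinitely many points where this holds for all coefficients of the series defining $f_\beta$. Then $f_\beta$ is defined over $F_P$ for every $\beta\in\pi^cA_P^n$.

For $P\in T$, choose a non-unit $z_P\in A_P\cap O_P^\times$. Given $\delta_P\in\pi^{5c}z_P^{-1}A_P^n$, put $v=\pi^{4c}/z_P$ and $\beta=\delta_P/v$. We obtain a point $f_\beta(v)\in X(F_P)$. Its $y$-part is $y(x_\eta)+\delta_P+e_P(\delta_P)$, with $e_P$ as in (1).

**Step 4: the linear problem.** Consider
$$\partial:\ M=A_U\oplus\bigoplus_{P\in S}g_P^3A_P\oplus\bigoplus_{P\in T}z_P^{-1}A_P\longrightarrow\bigoplus_{P\in S\cup T}O_P,\qquad \partial(\delta)_P=\delta_U-\delta_P.$$
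Modulo $\pi$, its cokernel is
$$H^1\Big(\mathcal C_0,\ \mathcal O\big(\textstyle\sum_{P\in T}\operatorname{div}z_P-3\sum_{P\in S}\operatorname{div}g_P\big)\Big),$$
where each divisor is the Cartier divisor supported at $P$ with the indicated local equation. This group vanishes once $T$ has enough points on every component. Fix such a $T$.

By completeness, $\partial$ is surjective. Its target is complete and torsion-free, hence topologically free over $k[[\pi]]$. So $\partial$ has a $k[[\pi]]$-linear right inverse $\iota$.

**Step 5: matching.** The points (a), (b), (c) have equal $y$-parts on all branches exactly when
$$\partial\delta=\kappa+e(\delta).$$
For $P\in S$ we have $\kappa_P=y(\varphi_P)-y(a)$ and $e_P=0$. For $P\in T$ we have $\kappa_P=y(x_\eta)-y(a)$. All the $\kappa_P$ are divisible by $\pi^{5c}$.

By (1), the map $\delta\mapsto\iota(\kappa+e(\delta))$ is a contraction of $\pi^{5c}M^n$. Its fixed point solves the equation. By $(*)$, the resulting local points agree on all branches and lie on $X$.

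Each affine coordinate is now an element of $A_U$ that lies in $F_P\cap O_P$ for all $P\in S\cup T$. Its local denominators define an invertible sheaf on the formal completion of $\mathcal C$, of which this coordinate and $1$ are global sections. By Grothendieck's existence theorem, the coordinate lies in $F$.

We obtain $x\in X(F)$ with $d(x,x_\eta)\le|\pi|^{2c}$, and with $x-\varphi_P\in g_P^2A_P^m$ for $P\in S$. ∎

## 4. Weak approximation

Let $X$ be an SRC variety over $k(B)$. For $b\in B$, choose a local parameter $t_b\in k(B)$ and put $K_b=k((t_b))$.

A point $\varphi\in X(\operatorname{Frac}k[[\sigma,t_b]])$ has a specialization $\varphi|_{\sigma=0}\in X(K_b)$. We write $d_{t_b}$ for the $t_b$-adic distance, computed in $k((\sigma))((t_b))$.

In this section $F_0=k((\pi))(B)$, with the $\pi$-adic absolute value, and $r$ is the constant of Proposition 3.1. The next lemma is essentially the principle of Roth and Starr [RS09].

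**Lemma 4.1.** *Let $s\in X(k(B))$. For finitely many $b$, let $\varphi_b\in X(\operatorname{Frac}k[[\sigma,t_b]])$ satisfy $\varphi_b|_{\sigma=0}=s$. After a substitution $\sigma=\pi^j$, there is for every $N$ a point $s'\in X(k((\pi))(B))$ with $s'|_{\pi=0}=s$ and $d_{t_b}(s',\varphi_b)\le|t_b|^N$.*

*Proof.* Choose $j$ with $|\pi|^j\le r$. Apply Proposition 3.1 to $\mathcal C=B\times\operatorname{Spec}k[[\pi]]$, with $x_\eta=s$. Use $\varphi_b$ at the given points and $s$ at all other points. Prescribe the horizontal primes $(t_b)$. ∎

*Proof of Theorem B.* Let $x_b\in X(K_b)$ be given for $b$ in a finite set $S_0$. We want to approximate these points within $|t_b|^N$.

**Step 1: a pencil of covers.** After a small perturbation, the $x_b$ lie in an open subset of $X$ that is étale over $\mathbb A^n$. Approximate their images by one point of $\mathbb A^n(k(B))$ and take its fibre. Add a disjoint copy of a rational point of $X$, which exists by [GHS03, dJS03].

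This gives a finite étale algebra $L=k(B)[w]/(f)$, with $f$ monic, and a point $z\in X(L)$. Write $z(u)$ for the point corresponding to a root $u$ of $f$. At *every* $b\in B$, the polynomial $f$ has a root $w_b\in K_b$. For $b\in S_0$, the implicit function theorem lets us choose it so that $d(z(w_b),x_b)\le|t_b|^N$.

Let $S\supset S_0$ be a finite nonempty set outside which $L$ is unramified and $X$ has good SRC reduction. Rescale $w$ so that $f$ is integral at $S$. Let $\Delta$ be the discriminant of $f$.

Approximate the roots $w_b$, for $b\in S$, by one element $h\in k(B)$. Approximate the polynomials $f/(w-w_b)$ by one monic polynomial $g_1\in k(B)[w]$. Put
$$g=(w-h)g_1,\qquad f_\lambda=f+\lambda(g-f).$$
We may arrange that $g\equiv f\pmod{t_b\Delta^2}$ and $h\equiv w_b\pmod{t_b\Delta}$ for $b\in S$. Then $g$ is separable. For $b\in S$, Hensel's lemma gives a root of $f_\lambda$,
$$w_b(\lambda)\in k[\lambda][[t_b]],\qquad w_b(0)=w_b,\quad w_b(1)=h.$$

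**Step 2: deforming $z$ along the pencil.** Put $\lambda=\pi^j$, with $|\lambda|\le r$, and $F=F_0[w]/(f_\lambda)$. Let $\mathcal C$ be the normalization of $B\times\operatorname{Spec}k[[\pi]]$ in $F$. It is a disjoint union of surfaces, and we apply Proposition 3.1 to each of them.

In $F_\eta$, the polynomial $f$ has a unique root $u_\eta$ with $|u_\eta-w|\le|\lambda|$. Put $x_\eta=z(u_\eta)$. Now let $P$ be a closed point over $b\in B$.

Suppose $b\in S$. Then $w\in A_P$ and $f(w)\in\lambda t_b\Delta^2A_P$. Since $\Delta$ is a combination of $f$ and $f'$, the element $f'(w)$ divides $\Delta$ in $A_P$. Hensel's lemma gives a root $u_P\in A_P$ of $f$ with $u_P\equiv w\pmod\lambda$. Put $\varphi_P=z(u_P)$. It equals $x_\eta$ on each branch.

Suppose $b\notin S$. Then $f$ splits over $K_b$. There is a $K_b$-morphism $\Phi:\mathbb P^1\to X$ with $\Phi(u)=z(u)$ for all roots $u$, constructed as follows. Take a very free curve in the closed fibre through the reductions of the points $z(u)$ [Kol96, IV.3.9]. Compose it with a general self-map of $\mathbb P^1$ of large degree. It then passes through these reductions at distinct finite parameters $a_u$, and is unobstructed with these points fixed. Lift it to $k[[t_b]]$ with $a_u\mapsto z(u)$, and compose with a polynomial sending each $u$ to $a_u$.

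Put $\varphi_P=\Phi(w)$. The absolute value of each $F_\wp$ is trivial on $K_b$, so $d(\varphi_P,x_\eta)\le|w-u_\eta|\le r$.

For $b\in S_0$, the homomorphism $w\mapsto w_b(\lambda)$ picks out a point $P$ with $A_P=k[[\pi,t_b]]$. At this point $u_P=w_b$. Prescribing the horizontal primes $(t_b)$ at these points, we obtain $z'\in X(F)$ with
$$d_{t_b}\big(z'(w_b(\lambda)),x_b\big)\le|t_b|^N\qquad(b\in S_0).\tag{2}$$

**Step 3: moving to the other end of the pencil.** An algebraic closure of $k((\pi))$ has a $k$-automorphism taking $\lambda$ to $\lambda'=1+\pi$, since both elements are transcendental over $k$. Apply it to the coefficients of $z'$. Their images lie in a finite extension $k((\sigma))$ of $k((\pi))$. We get
$$z''\in X\big(k((\sigma))(B)[w]/(f_{\lambda'})\big).$$
Inequality (2) is preserved. So the points
$$\varphi_b=z''(w_b(\lambda'))\in X(\operatorname{Frac}k[[\sigma,t_b]])$$
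satisfy $d_{t_b}(\varphi_b,x_b)\le|t_b|^N$.

Since $f_{\lambda'}\equiv g\pmod\sigma$, the polynomial $f_{\lambda'}$ has a unique root $\tilde h\in k(B)[[\sigma]]$ reducing to $h$. By uniqueness, $\tilde h=w_b(\lambda')$ in $K_b[[\sigma]]$. Hence all the $\varphi_b$ specialize at $\sigma=0$ to the same global point
$$s=z''(\tilde h)|_{\sigma=0}\in X(k(B)).$$
Lemma 4.1 now gives the required approximation over $k((\pi))(B)$. By (S), we get one over $k(B)$. ∎

## 5. R-equivalence is closed under specialization

From now on $\operatorname{char}k=0$. In Sections 5 and 6, $X$ is an SRC variety over $k(B)$. We fix $b\in B$ and put $t=t_b$ and $K=k((t))$.

Let $r$ be the constant of Proposition 3.1 for $\pi=t$ and $F_0=K$. Fix $N$ with $|t|^N<r$.

Put $\mathbb F=\operatorname{Frac}k[[\tau,t]]$. One can view $\varphi\in X(\mathbb F)$ as a $K$-analytic disc $|\tau|<1$ in $X$, with centre $\varphi|_{\tau=0}$. The distance $d_t$ compares two such discs near their boundary.

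**Lemma 5.1.** *If $\varphi,\varphi'\in X(\mathbb F)$ and $d_t(\varphi,\varphi')<r$, then $\varphi|_{\tau=0}$ and $\varphi'|_{\tau=0}$ are R-equivalent in $X(K)$.*

*Proof.* We construct a rational curve that runs out along the first disc and returns along the second. The function $\tau$ on this curve must have poles. We use weak approximation to fill in the curve near those poles.

For $l\ge2$, define an absolute value on $\mathbb F$ by
$$\Big|\sum c_{ij}\tau^it^j\Big|_l=\max_{c_{ij}\ne0}|t|^{j+i/l}.$$
As $l\to\infty$, these converge pointwise to the $t$-adic absolute value. Fix $l$ such that $\varphi$ and $\varphi'$ have distance less than $r$ for $|\cdot|_l$.

Suppose $\tau$ is given a value in a complete extension $E$ of $K$, and $\tau^l/t$ is a unit whose residue is transcendental over $k$. Then substitution defines an isometric embedding $(\mathbb F,|\cdot|_l)\to E$.

*The filling.* Substitute $t=t_1^l$ and $\tau=t_1/u$ in $\varphi$. This gives a point $\gamma\in X(k((u))((t_1)))$.

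By Puiseux's theorem, the algebraic closure of $k((u))$ is $\bigcup_e k((u^{1/e}))$. Apply Theorem B over this constant field, to the curve $B_1$ with function field $k(B)(t_1)$. We obtain $e\ge1$ and, with $u=\sigma^e$, a point
$$\psi\in X\big(k((\sigma))(B_1)\big)\subset X(\operatorname{Frac}k[[\sigma,t_1]])$$
such that $d(\psi,\gamma)\le r$ in $k((\sigma))((t_1))$.

*The surface.* On $\mathbb P^1_K$ with coordinate $z$, put
$$w=\frac{z^l}{t},\qquad \tau=\frac{z}{(w-1)^e},\qquad\text{so that}\qquad \frac{\tau^l}{t}=\frac{w}{(w-1)^{el}}.\tag{3}$$
Let $\mathcal C$ be the normalization in $K(z)$ of the projective $w$-line over $k[[t]]$. By (3), substitution embeds $(\mathbb F,|\cdot|_l)$ isometrically in each $F_\eta$. Let $x_\eta$ be the image of $\varphi$.

Let $P$ be a closed point with $w(P)\ne1$. By (3), $\tau^l\in tA_P$, so $\tau\in A_P$ by normality. Substitution gives a map $k[[\tau,t]]\to A_P$, compatible with the embeddings in the fields $F_\wp$. It therefore extends to $\mathbb F\to F_P$. Let $\varphi_P$ be the image of $\varphi$ if $w(P)\ne\infty$, and the image of $\varphi'$ if $w(P)=\infty$. In both cases $d(\varphi_P,x_\eta)\le r$ on the branches.

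Now suppose $w(P)=1$. Let $\omega=w^{1/(el)}\in k[[w-1]]\subset A_P$, and put
$$t_1=z/\omega^e,\qquad\sigma=(w-1)/\omega.$$
Then $t_1^l=t$ and $\tau=t_1/\sigma^e$. This defines a map $k[[\sigma,t_1]]\to A_P$. For each branch it extends to an isometric embedding $k((\sigma))((t_1))\to F_\wp$ taking $\gamma$ to $x_\eta$. Let $\varphi_P$ be the image of $\psi$. Again $d(\varphi_P,x_\eta)\le r$.

*Conclusion.* The $K$-points $z=0$ and $z=\infty$ define horizontal primes at closed points with $w=0$ and $w=\infty$. The function $\tau$ vanishes at both, since $el\ge2$. So the local points $\varphi_P$ specialize at these primes to $\varphi|_{\tau=0}$ and $\varphi'|_{\tau=0}$.

Proposition 3.1 gives a point of $X(K(z))$ with the same two specializations. This is a $K$-morphism $\mathbb P^1\to X$ joining the two centres. ∎

Taking $\varphi$ and $\varphi'$ constant shows that points of $X(K)$ at distance at most $|t|^N$ are R-equivalent.

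**Proposition 5.2.** *Let $\Omega$ be an algebraic closure of $k((\tau))$. Suppose $\varphi,\varphi'\in X(k((\tau))(B))$ are R-equivalent over $\Omega((t))$. Then $\varphi|_{\tau=0}$ and $\varphi'|_{\tau=0}$ are R-equivalent over $K$.*

*Proof.* By (K), choose $f:\mathbb P^1\to X$ over $\Omega((t))$ with $f(0)=\varphi$ and $f(\infty)=\varphi'$. Following Hassett's observation in [RS09], consider
$$f(\sigma/t^i)\in X(\operatorname{Frac}\Omega[[\sigma,t]]).$$
This point specializes to $\varphi$ at $\sigma=0$. For large $i$, it is $t$-adically within $|t|^N$ of $\varphi'$. Lemma 4.1, over the constant field $\Omega$, gives
$$s\in X(\Omega((\pi))(B)),\qquad s|_{\pi=0}=\varphi,\qquad d_t(s,\varphi')\le|t|^N.$$

Choose a coordinate vector of $s$ in $A\otimes_kV$ that is nonzero modulo $\pi$. Here $V\subset k(B)^{m+1}$ is a finite-dimensional $k$-space, and $A\subset\Omega[[\pi]]$ is a finitely generated $\Omega$-algebra. Setting $\pi=0$ defines an $\Omega$-point $o$ of the irreducible variety $\operatorname{Spec}A$. At $o$, the vector represents $\varphi$.

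By (S), the last inequality holds for the specializations on a dense open subset of $\operatorname{Spec}A$. Since $\Omega$ is algebraically closed, the $\Omega$-points of this subset accumulate at $o$ in the $\tau$-adic topology. A point close enough to $o$ gives a vector in $\Omega\otimes V$ whose reduction in $\mathbb P(V)$ is the same as at $o$.

We thus obtain $\varphi''\in X(k((\tau^{1/e}))(B))$, for some $e$, with
$$\varphi''|_{\tau=0}=\varphi|_{\tau=0},\qquad d_t(\varphi'',\varphi')<r.$$
Apply Lemma 5.1 with $\tau^{1/e}$ in place of $\tau$. ∎

## 6. Exchanging the sheets of a double cover

For a finite-dimensional $k$-subspace $V\subset k(B)^{m+1}$, let $Q_V\subset\mathbb P(V)$ be the closed set of lines representing points of $X(k(B))$.

A *family* is a reduced quasi-projective $k$-scheme $Z$ with a morphism to some $Q_V$. Each $o\in Z(k)$ gives a point of $X(k(B))\subset X(K)$. Write $[o]$ for its R-equivalence class over $K$, and $[Z]$ for the set of all these classes.

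A *generic arc* at a closed point $o$ of an irreducible variety $Y$ is a morphism $\operatorname{Spec}k[[\tau]]\to Y$ sending the closed point to $o$ and the generic point to the generic point. Generic arcs exist: resolve singularities, and send local parameters to algebraically independent elements of $\tau k[[\tau]]$.

**Lemma 6.1.** *For families $Z$ and $T$, the set $\{(o,o'):[o]=[o']\}$ is a countable union of closed subsets of $Z\times T$.*

*Proof.* Let $k_0\subset k$ be a countable algebraically closed field over which all the data are defined. Suppose $[o]=[o']$. Let $Y$ be the smallest closed subvariety of $Z\times T$ defined over $k_0$ and containing $(o,o')$. There are only countably many such $Y$, so it suffices to show that the two classes agree at every point of $Y(k)$.

Take a generic arc at such a point. It gives an $\Omega$-point of $Y$, with $\Omega$ as in Proposition 5.2. This point and $(o,o')$ are both generic over $k_0$, so they are conjugate under $\operatorname{Aut}(\Omega/k_0)$. That group acts coefficientwise on $\Omega((t))$ and preserves R-equivalence. The two points of $X(k((\tau))(B))$ given by the arc are therefore R-equivalent over $\Omega((t))$. Apply Proposition 5.2. ∎

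Say that a set of classes has *dimension at most $j$* if it is contained in $\bigcup_i[T_i]$, for countably many irreducible projective families $T_i$ of dimension at most $j$. Only the empty set has negative dimension. Let $q$ be the dimension of $X(K)/R$.

The number $q$ is finite. Indeed, a class is determined by the reduction modulo $t^N$ of any of its points, and by Theorem B every class meets $X(k(B))$. The countably many spaces $V=H^0(B,\mathcal O(jb))^{m+1}$ account for all of $X(k(B))$.

Stratify $Q_V$ by the $t$-adic order of the coordinate vector. On each stratum, reduction modulo $t^N$ is a morphism to the $mN$-dimensional jet variety of $\mathbb P^m$. Finitely many subvarieties of dimension at most $mN$ meet all its nonempty fibres. Taking their closures shows that $q\le mN$.

**Lemma 6.2.** *Let $D$ be a connected curve, and let $Z\to D$ be flat and projective with fibres of pure dimension $q$. Suppose $Z_{\rm red}$ is a family. Then for any $\theta,\theta'\in D(k)$, the symmetric difference of $[Z_\theta]$ and $[Z_{\theta'}]$ has dimension less than $q$.*

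*Proof.* We may replace $D$ by an irreducible component, and then $Z$ by an irreducible component. By flatness, this component maps onto $D$ and has dimension $q+1$.

By Lemma 6.1 and the definition of $q$, the variety $Z$ is covered by the images of countably many irreducible closed sets $Y\subset Z\times T$ on which the two classes agree. Here each $T$ is a projective family of dimension at most $q$. These images are closed and $k$ is uncountable, so one $Y$ maps onto $Z$. Replace $T$ by the closure of the image of $Y$, and consider the proper map $Y\to D\times T$.

If this map is surjective, then $[Z_\theta]=[T]$ for every $\theta$.

Otherwise its image has dimension at most $q$, whereas $\dim Y\ge q+1$. Every component of every nonempty fibre then has positive dimension. Hence every point of $Z_\theta$ lies on a complete curve in $Z_\theta$ along which the class is constant. A general hyperplane section of $Z_\theta$ meets all these curves. So $[Z_\theta]$ has dimension less than $q$ for every $\theta$. ∎

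**Proposition 6.3.** *For $X$ defined over $k(B)$, the set $X(K)/R$ has one element.*

*Proof.* Fix $x\in X(K)$, and let $T$ be an irreducible projective family of dimension $q$. We shall show that
$$[T]\setminus\{[x]\}\ \text{ has dimension less than }q.\tag{4}$$
This suffices. By (4), the complement of $\{[x]\}$ in $X(K)/R$ has dimension less than $q$. A single class has dimension $0$, so $q>0$ is impossible. Thus $q=0$, and the complement is empty.

**Step 1: a point on a double cover.** Let $(a,p)$ be coordinates on $\mathbb A^2$. Over an algebraic closure of $k(T\times\mathbb A^2)$, consider the double cover of $B$ given by
$$u^2=t^2+2at+p^2.$$
It is connected, since the right side has simple zeros. It has two places $b_+,b_-$ over $b$, at which $u=p$ and $u=-p$.

Let $y_T\in X(k(T)(B))$ be the generic member of $T$. By Theorem B, there is a point $s$ of $X$ over the function field of the cover with
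$$d_t(s,x)\le|t|^N\ \text{ at }b_+,\qquad d_t(s,y_T)\le|t|^N\ \text{ at }b_-.\tag{5}$$
It is defined over $E(B)(u)$ for some finite extension $E$ of $k(T\times\mathbb A^2)$.

Represent $s$ by a column vector, and let $\bar s$ be its conjugate under $u\mapsto-u$. Then
$$s\,\bar s^{\mathsf T}=\alpha+u\beta,$$
with $\alpha$ symmetric and $\beta$ antisymmetric. After clearing denominators, their entries lie in $E\otimes_k\Lambda$ for a finite-dimensional $k$-space $\Lambda\subset k(B)$.

Choose a variety $W$ with function field $E$, projective over $T\times\mathbb A^2$, on which $[\alpha:\beta]$ is a morphism to the projective space of pairs of matrices with entries in $\Lambda$. By flattening, there is a sequence of point blow-ups $\Sigma\to\mathbb A^2$ such that, after replacing $W$ by its strict transform, $W\to\Sigma$ is flat and projective. Its fibres have pure dimension $q$. Each fibre maps onto $T$, because $W\to T\times\Sigma$ is proper and dominant.

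Let $D\subset\Sigma$ be the inverse image of the pair of lines $a=\pm p$. It is a connected curve. Put $Z=W\times_\Sigma D$.

**Step 2: the first sheet makes $Z_{\rm red}$ a family.** Over $D$ the cover splits as $u=\pm(t+a)$. We follow the sheet $u=t+a$.

Let $o\in Z(k)$, with values $(a_0,p_0)$ and $[\alpha_0:\beta_0]$. Put
$$\mu_o=\alpha_0+(t+a_0)\beta_0.$$
This matrix is nonzero, since its symmetric and antisymmetric parts do not both vanish.

Take a generic arc of $W$ at $o$, which gives an embedding $E\subset k((\tau))$. In $k(B)[[\tau]]$, the element $t^2+2at+p^2$ has a unique square root $u_1$ with $u_1\equiv t+a_0\pmod\tau$. Let $s_1,s_2\in X(k(B))$ be the specializations at $\tau=0$ of $s|_{u=u_1}$ and $s|_{u=-u_1}$. Reducing $\alpha+u_1\beta$ modulo $\tau$ shows that $\mu_o$ is proportional to $s_1s_2^{\mathsf T}$.

The entries of $\mu_o$ lie in $\Lambda+t\Lambda$, whose nonzero elements have bounded $t$-adic order. So for one large $j$, the vector
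$$\mu_o\cdot(1,t^j,\dots,t^{mj})^{\mathsf T}$$
is nonzero for every $o$. It represents $s_1$. This formula defines a morphism $Z_{\rm red}\to Q_V$ for a suitable $V$, and $[o]=[s_1]$.

**Step 3: the classes over the two lines.** Suppose $p_0\ne0$. Then $t^2+2at+p^2$ is a unit of $k[[\tau,t]]$, so $u_1\in k[[\tau,t]]$. Thus $\varphi=s|_{u=u_1}$ lies in $X(\mathbb F)$ and has centre $s_1$.

If $a_0=p_0$, then $u_1|_{t=0}=p$, so $\varphi$ is the expansion of $s$ at $b_+$. By (5) and Lemma 5.1, $[o]=[x]$.

If $a_0=-p_0$, then $u_1|_{t=0}=-p$, so $\varphi$ is the expansion of $s$ at $b_-$. Along the arc, $y_T$ is also a point of $X(\mathbb F)$. By (5) and Lemma 5.1, $[o]$ is the class of the image of $o$ in $T$.

Therefore $[Z_\theta]=\{[x]\}$ for $\theta$ over $(a,p)=(1,1)$, and $[Z_{\theta'}]=[T]$ for $\theta'$ over $(-1,1)$. Lemma 6.2 gives (4). ∎

## 7. Proof of Theorem A

The field $K$ embeds in $k((t))$, with $t$ a uniformizer of $K$ and $k$ uncountable and algebraically closed. This extension is elementary by the Ax–Kochen–Ershov theorem. The existence of a morphism $\mathbb P^1\to X$ of a given degree through two given points therefore descends to $K$. In view of (K), we may assume $K=k((t))$.

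It remains to remove the assumption that $X$ comes from the function field of a curve. Let $x,x'\in X(K)$, and let $\mathcal X\subset\mathbb P^m_{k[[t]]}$ be the closure of $X$. Let $r$ be the constant of Proposition 3.1 for $X$ over $F_0=K$.

Since $X$ is smooth, Elkik's lemma [Elk73, Lemme 1] gives an integer $h$ with the following property. For every $N>2h$ and every $t$-adically complete, $t$-torsion-free local $k[[t]]$-algebra $A$, each point of $\mathcal X(A/t^N)$ is congruent modulo $t^{N-h}$ to a point of $\mathcal X(A)$.

Choose $N>2h$ so large that $|t|^{N-h}\le r$. By (K), we may also assume that the balls of radius $|t|^{N-h}$ around $x$ and $x'$ each lie in one R-equivalence class.

Apply Greenberg's approximation theorem [Gre66] to the Hilbert scheme with two marked points. We obtain a triple $(\mathcal Y,y,y')$, congruent to $(\mathcal X,x,x')$ modulo $t^N$, that is defined over the henselization of $k[t]_{(t)}$. Being smooth and geometrically rationally connected is an open condition on the Hilbert scheme. So for large $N$, the generic fibre $Y$ is an SRC variety.

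The variety $Y$ is defined over the function field of a curve having $K$ as a completion. By Proposition 6.3 and (K), there is a $K$-morphism $f:\mathbb P^1\to Y$ with $f(0)=y$ and $f(\infty)=y'$.

Let $\mathcal C$ be a normal projective model of $\mathbb P^1_K$ on which $f$ extends to a morphism to $\mathcal Y$. Let $A$ be one of the rings $A_P$, or the valuation ring of one of the fields $F_\eta$. Then $f$ gives a point of $\mathcal Y(A/t^N)=\mathcal X(A/t^N)$. Elkik's lemma yields points $\varphi_P$ and $x_\eta$ of $\mathcal X$ congruent to $f$ modulo $t^{N-h}$. They satisfy $d(\varphi_P,x_\eta)\le r$ on every branch.

The constant $r$ does not depend on $\mathcal C$, so Proposition 3.1 applies. Prescribe the horizontal primes given by $0$ and $\infty$. We obtain a $K$-morphism $\mathbb P^1\to X$ whose values at $0$ and $\infty$ are within $|t|^{N-h}$ of $x$ and $x'$. Hence $x$ and $x'$ are R-equivalent.

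The assertion about finite subsets follows from (K). ∎

**Remark.** The proof of Lemma 5.1 uses Puiseux's theorem in an essential way. The analogue of Theorem A in positive residue characteristic is not proved here. Neither is Colliot-Thélène's question for the global fields $\mathbb C(B)$.
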